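\documentclass[reqno,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\adj}{adj}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

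\begin{document}

\title{Parallel Algorithms for Resolution of Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a variety over $\Q$ given by equations in a fixed number of variables, we
show that a strong embedded resolution of singularities can be computed in
polynomial time, and even in the parallel complexity class NC. Strong means
that the smooth locus is left untouched. The same holds for the
principalization of an ideal. For equations of degree $d$ in $N$ variables, the
running time is $d^{2^{O(N)}}$ times a polynomial in the length of the input.
The known bounds for Hironaka's algorithm lie in the Grzegorczyk class
$\mathcal E^{N+3}$. Our construction has two steps. First, we close the input
under derivatives and discriminants, and find a resolution by toric methods.
Second, we glue translates of an open part of this resolution, which removes
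all centers outside the singular locus. The result is a single blow--up along
an explicit ideal. Hironaka's theorem is not used in the proof.
\end{abstract}

\section{Introduction}\label{sec:intro}

Normalization removes the singularities of a variety in codimension one, and for
curves it removes all of them. In \cite{BDLPSS}, it is computed in parallel by
splitting the algorithm of \cite{dJ, GLS} into independent tasks. In higher
dimension, many questions of algebraic geometry and singularity theory require
a resolution of singularities instead. In characteristic zero, resolutions exist
by \cite{Hi}. Constructive proofs are given in \cite{Vi, BM, Wl}, and there are
implementations, see \cite{BS} and the comparison in \cite{BF}. For curves,
polynomial time algorithms are known, see \cite{Tei, Ko}. In arbitrary
dimension, the reference point is the estimate of \cite{BGMW}, continued in
\cite{BGMW2}. It places Hironaka's algorithm on an $N$--dimensional variety in the
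Grzegorczyk class $\mathcal E^{N+3}$. For comparison, every tower of
exponentials of fixed height lies in $\mathcal E^3$. The shorter proofs of
\cite{AdJ, BP} give weak resolutions, which may modify the smooth locus.

We show that strong resolution admits a doubly exponential bound, as Gr\"obner
bases do, and that it can be parallelized completely. Throughout, $K$ is a field
of characteristic zero, and $d\ge2$. Geometric statements refer to the algebraic
closure $k$ of $K$. We abbreviate simple normal crossings by \emph{snc}.

\begin{thm}\label{thm:main}
Consider ideals of $K[x_1,\dots,x_N]$.
\begin{enumerate}
\item Let $\fa\neq0$ be generated in degree at most $d$. There is an ideal $J$,
generated in degree at most $d^{2^{O(N)}}$, with $V(J)\subseteq V(\fa)$, such that the
blow--up $Z$ of $\A^N$ along $J$ is smooth and $\fa\OO_Z$ is the ideal of a divisor
with snc support.
\item Let $X\subsetneq\A^N$ be an irreducible variety. Suppose that its ideal and a
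further ideal $\fd$ are generated in degree at most $d$, and that
$X\not\subseteq V(\fd)$. Set $S=\Sing(X)\cup V(\fd)$. There is an ideal $J$, generated
in degree at most $d^{2^{O(N)}}$, with $V(J)\subseteq S$, such that the following
hold. The blow--up $Z$ along $J$ is smooth, $\fd\OO_Z$ is invertible, and the preimage
of $S$ is an snc divisor $E$. The strict transform of $X$ is smooth and
transversal to all strata of $E$.
\item Let $K=\Q$, and let the generators be given in dense form, with total
bit length $b$, together with the codimension of $X$ in case \textup{(2)}. Then
generators of $J$ can be computed deterministically in time
$b^{O(1)}d^{2^{O(N)}}$. For fixed $N$, they can be computed in NC, that is, by
uniform circuits of polynomial size and polylogarithmic depth.
\end{enumerate}
If the given generators are homogeneous, then so is $J$. Hence, the same
statements hold in projective space.
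\end{thm}

We obtain less than \cite{BGMW} in two respects. Our resolution is not
functorial, and we do not factor it into blow--ups with smooth centers.

Section \ref{sec:proj} attaches to the input a finite set of polynomials, and
shows that the complement of their zero set has smooth initial degenerations.
Section \ref{sec:trop} turns this into a weak resolution of controlled size.
Section \ref{sec:transl} passes from the weak resolution to a strong one. The
cost of the algorithm is determined in Section \ref{sec:compl}.

\section{Projection Sets}\label{sec:proj}

We call a quantity \emph{moderate} if its absolute value is at most
$d^{2^{O(N)}}$, with an absolute implied constant. A moderate number raised to a
power $N^{O(1)}$ is again moderate. In particular, so are the minors of size at
most $N+1$ of a matrix with moderate entries.

Write $\partial_l=\partial/\partial x_l$. The \emph{level} of a non--constant
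polynomial is the largest $i$ such that $x_i$ occurs in it. For $g,h$ of level
$i$, let $(gh)_{\rm red}$ be the product of the distinct irreducible factors of
$gh$ which involve $x_i$. Let $\disc(g,h)$ be its discriminant with respect to
$x_i$. This is a non--zero polynomial in $x_1,\dots,x_{i-1}$. Scalar factors will
play no role.

\begin{defn}
A \emph{projection set} is a finite set $\F$ of non--constant polynomials,
called its \emph{members}, with the following properties:
\begin{enumerate}
\item $x_1,\dots,x_N\in\F$.
\item For $g\in\F$, each $\partial_lg$ is a member or a constant.
\item For $g,h\in\F$ of equal level, $\disc(g,h)$ is a member or a constant.
\end{enumerate}
\end{defn}

Iterated discriminants go back to Jung's method. Combined with derivatives, they
appear in real and $p$--adic cell decomposition, see \cite{Col, Coh}. A local
analytic counterpart with polynomial bounds is developed in \cite{BN}. It will
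be essential in Section \ref{sec:transl} that (2) involves all the variables.

\begin{algorithm}[H]
\caption{Projection set}\label{alg:proj}
\begin{algorithmic}[1]
\REQUIRE A finite set $\mathcal G$ of polynomials.
\ENSURE A projection set containing the non--constant elements of $\mathcal G$.
\FOR{$i=N,\dots,1$}
\STATE let $\mathcal G'$ be the set of non--constant partial derivatives, of all
orders $\geq0$, of the elements of $\mathcal G\cup\{x_i\}$;
\STATE $\F_i:=\{g\in\mathcal G'\mid g\text{ has level }i\}$;
\STATE $\mathcal G:=(\mathcal G'\setminus\F_i)\cup\{\disc(g,h)\mid g,h\in\F_i\}$;
\ENDFOR
\RETURN $\F_1\cup\dots\cup\F_N$;
\end{algorithmic}
\end{algorithm}

\begin{lem}\label{lem:size}
Suppose that $\mathcal G$ consists of moderately many polynomials of degree at most
$(N+1)d$. Then the cardinality $M$ of the output $\F$ and the maximal degree $D$
of its members are moderate.
\end{lem}

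\begin{proof}
Suppose that a pass of the loop starts with $s$ polynomials of degree at most $e$.
It ends with at most $2(s+1)^2(e+1)^{2N}$ polynomials of degree at most $8e^2$.
There are $N$ passes.
\end{proof}

Fix a projection set $\F$. Its members embed
$U=\A^N\setminus V(\prod_{g\in\F}g)$ as a closed subvariety into the torus
$T=\mathbb G_m^M$. The character of $T$ with exponent $a\in\Z^M$ restricts to the
monomial $\F^a=\prod_{g\in\F}g^{a_g}$. The \emph{tropical variety} $\Trop(U)$ is the
set of all vectors $(v(g))_{g\in\F}\in\R^M$, where $v$ runs through the real
valuations of $k(x_1,\dots,x_N)$ which are trivial on $k$. By \cite{BG}, it is the
support of a rational fan of pure dimension $N$. For $w\in\Z^M$, set
\[
A_w=k[t]\big[(t^{-w_g}g)^{\pm1}\mid g\in\F\big]\subseteq k[t^{\pm1}]\otimes k[U].
\]
The scheme $\Spec A_w/(t)$ is the \emph{initial degeneration} of $U$ at $w$. We will
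use the following criterion, which is valid for any closed subvariety of a torus.

\begin{thm}[\cite{Te, HK, LQ}]\label{thm:schoen}
Suppose that all initial degenerations of $U$ are smooth. Let $\Sigma$ be a
unimodular fan with support $\Trop(U)$, and let $\overline Y$ be the closure of $U$
in the toric variety $X_\Sigma$. Then $\overline Y$ is complete, and the
multiplication map $T\times\overline Y\to X_\Sigma$ is smooth. In particular,
$\overline Y$ is smooth, and $\overline Y\setminus U$ is an snc divisor whose components
are locally defined by characters.
\end{thm}

In detail, \cite[Theorem 1.2]{Te} provides one fan for which the closure is
complete and the multiplication map is faithfully flat. The fibers of this map
are the initial degenerations, so it is smooth, see \cite[Proposition 3.9]{HK}. By
\cite[Theorem 1.5]{LQ}, the same then holds for every fan with support $\Trop(U)$.

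\begin{prop}\label{prop:smooth}
For a projection set, all initial degenerations of $U$ are smooth.
\end{prop}

\begin{proof}
Let $A^{(i)}\subseteq A_w$ be the $k[t]$--algebra generated by the
$(t^{-w_g}g)^{\pm1}$ with $g$ of level at most $i$. We show by induction on $i$ that
$A^{(i)}/(t)$ is regular. This is clear for $i=0$. Let $\fn$ be a maximal ideal of
$A^{(i)}$ containing $t$. Let $(R,\fm)$ be the completion of $A^{(i-1)}$ at
$\fn\cap A^{(i-1)}$. By induction, $R$ is regular, and $t$ is part of a regular system of
parameters. Hence, every unit of $R[1/t]$ is a power of $t$ times a unit of $R$.
Write $z=x_i$.

\emph{The roots.} Members of level less than $i$ are units of $R[1/t]$. For members
$g,h$ of level $i$, it follows that $\disc(g,h)$ is a unit. So are the leading
coefficients of $g$ and $h$ with respect to $z$, since they are multiples of
derivatives. In particular, $(g^2)_{\rm red}$ defines a finite \'etale cover of
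$\Spec R[1/t]$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA}, these covers split after
adjoining a root $t^{1/e}$. This base change replaces $w$ by $ew$, and leaves
$A^{(i)}/(t)$ unchanged. We may thus assume that each member of level $i$ is a unit of
$R[1/t]$ times a product of factors $z-b$, with $b$ in a finite set
$\mathcal R\subseteq R[1/t]$. The difference of two distinct elements of $\mathcal R$ is a
unit of $R[1/t]$, because it divides some $\disc(g,h)$. Note that $0\in\mathcal R$.

By a \emph{chart}, we mean a ring $R[u]_{(\fm,u-c)}$ with $c\in k$ and
\[
u=(z-a)/t^s,\qquad a\in\mathcal R,\quad s\in\Z.
\]
For $b\in\mathcal R$, we have $z-b=t^su+(a-b)$. Up to a power of $t$, this is either
$u-u_b$ with $u_b=(b-a)/t^s\in R$, or a unit of $R$ plus an element of $tR[u]$. So each
member $h$ of level $i$ can be written as
\begin{equation}\label{eq:factor}
h=t^\nu h_0,\qquad h_0\in R[u],\qquad \overline h_0\neq0\text{ in }k[u]=R[u]/\fm R[u].
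\end{equation}

\emph{Adjoining one member at a time.} By flatness, $B=R\otimes_{A^{(i-1)}}A^{(i)}$ is the
subring of $R[1/t](z)$ generated over $R$ by the $(t^{-w_g}g)^{\pm1}$ with $g$ of level
$i$. The ideal $\fn$ extends to a maximal ideal of $B$, with the same completed local
ring. It suffices to show that $B_\fn$ is a chart, since a chart is regular modulo $t$.

Order the members of level $i$ by increasing degree in $z$, starting with $z$ itself.
Let $S_j$ be the local ring at $\fn$ of the subring generated by the first $j$ of
them. Then $S_1$ is a chart, with $u=z/t^{w_z}$. Suppose that $S_j=R[u]_{(\fm,u-c)}$ is a
chart, and let $h$ be the next member. The derivative $\partial h/\partial z$ is a non--zero
constant, a member of lower level, or an earlier member. So it is a power of $t$ times
a unit of $S_j$. Write $h$ as in \eqref{eq:factor}.

If $\overline h_0(c)\ne0$, then $h_0$ is a unit of $S_j$. Since $t^{-w_h}h$ is a unit of
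$B_\fn$ and $t\in\fn$, we get $\nu=w_h$, and $S_{j+1}=S_j$.

If $\overline h_0(c)=0$, then $\overline h_0$ is not constant, so $\overline h_0'\neq0$. Hence,
$\partial h_0/\partial u$ is not divisible by $t$ in $S_j$. But it is a power of $t$ times a
unit, so it is a unit. Thus, $c$ is a simple root of $\overline h_0$, and $h_0$ is a
unit of $S_j$ times one factor $u-u_b$. Now $t^{\nu-w_h}(u-u_b)$ is a unit of $B_\fn$, while
$u-u_b\in\fn$. Therefore, $r=w_h-\nu>0$. Set
\[
u'=(u-u_b)/t^r=(z-b)/t^{s+r}.
\]
Then $S_j[(t^{-w_h}h)^{\pm1}]=S_j[u'^{\pm1}]$. This is a localization of $R[u']$, since
$u=u_b+t^ru'$. So $S_{j+1}$ is a chart.
\end{proof}

\section{Resolution via Tropicalization}\label{sec:trop}

Let $\fa=\langle f_1,\dots,f_s\rangle$, with linearly independent non--constant $f_i$.
(If a generator is a non--zero constant, Theorem \ref{thm:main}(1) is trivial.) Let
$\F$ be a projection set which contains the $f_i$, with $M$ and $D$ moderate. To apply
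Theorem \ref{thm:schoen}, we need a small unimodular fan with a small projective
embedding. The dimension $M$ of the ambient space is large. What makes the bounds
possible is that the fan has dimension only $N$.

\begin{lem}\label{lem:trop}
The set $\Trop(U)$ is the union of moderately many $N$--dimensional cones. Each of
them spans a subspace with a basis of moderate integer vectors. Each is defined by
moderately many linear equations and inequalities with moderate integer coefficients.
\end{lem}

\begin{proof}
Set $\delta=D^N$. Let $\mathcal B\subseteq\F$ consist of $N$ algebraically independent members.
By B\'ezout's theorem, $k(x_1,\dots,x_N)$ has degree at most $\delta$ over $k(\mathcal B)$. For
$\omega\in\R^{\mathcal B}$, let $v_\omega$ be the monomial valuation of $k(\mathcal B)$ with weights
$\omega$. Let $E(\omega)$ be the set of vectors $(v(g))_{g\in\F}$, where $v$ extends $v_\omega$.
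It has at most $\delta$ elements.

For $a\in\Z^M$, let $P_a$ be the irreducible polynomial relation between $\mathcal B$ and
$\F^a$. Again by B\'ezout's theorem, it has total degree at most $((\|a\|_1+1)D)^N$, and at
most $\delta$ if $a$ is a unit vector. Regard $P_a$ as a polynomial in its last
variable. The numbers $\langle a,w\rangle$, $w\in E(\omega)$, are the negatives of the slopes of
its Newton polygon for $v_\omega$. These slopes vary continuously with $\omega$.

Taking unit vectors for $a$, we see that each coordinate of each $w\in E(\omega)$ has the
form $\lambda(\omega)$ with $\lambda$ in
\[
\Lambda=\{\,\omega\mapsto\langle\beta,\omega\rangle/c\ \mid\ \beta\in\Z^{\mathcal B},\
\|\beta\|_\infty\le\delta,\ 1\le c\le\delta\,\}.
\]
The hyperplanes $\lambda=\lambda'$, for distinct $\lambda,\lambda'\in\Lambda$, cut $\R^{\mathcal B}$ into
moderately many open chambers. Let $\mathcal C$ be one of them. For $\omega\in\mathcal C$, each
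$w\in E(\omega)$ determines a unique tuple $(\lambda_g)\in\Lambda^M$. The set of these tuples is
locally constant in $\omega$. Indeed, choose $a$ such that the numbers
$\sum a_g\lambda_g(\omega)$ are distinct for distinct tuples in $\Lambda^M$, and use the continuity
of the slopes of $P_a$. So the set of tuples is constant on $\mathcal C$.

Each of these at most $\delta$ tuples maps the closure of $\mathcal C$ onto a cone in
$\Trop(U)$, which has equations and inequalities as required. Choose $\omega\in\mathcal C$ with
$\Q$--linearly independent coordinates. The value group of $v_\omega$ has index $e\le\delta$ in
that of any extension. So all $e\lambda_g$ have integer coefficients, of size at most
$\delta^2$. This gives the required basis.

Finally, consider the points $w\in\Trop(U)$ which have $N$ coordinates that are linearly
independent over $\Q$. They are dense. For such a point, the corresponding members form a set
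$\mathcal B$ as above, and $w\in E(\omega)$ for some $\omega$ in a chamber. Since there are at
most $M^N$ sets $\mathcal B$, the lemma follows.
\end{proof}

Let $\mathcal A$ be the set of integer linear forms on $\R^M$ which consists of the
coordinate forms, the forms defining the cones of Lemma \ref{lem:trop}, and the
exponents of the monomials
\begin{equation}\label{eq:ratios}
x_i,\qquad x_i/x_j,\qquad f_i/f_j,\qquad f_i\,\partial_lg/g\quad(g\in\F,\ \partial_lg\neq0).
\end{equation}
Let $\Sigma_0$ be the set of those closed cells of the hyperplane arrangement $\mathcal A$
which lie in $\Trop(U)$. It is a fan of pure dimension $N$ with support $\Trop(U)$.
Working in each of the $N$--dimensional subspaces of Lemma \ref{lem:trop}, we see that it
has moderately many cones, and that its rays have moderate integer generators.

Polynomial bounds for the vectors in a unimodular triangulation of a simplicial cone are
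proved in \cite{vT}. We need a version for fans which also bounds a concave support
function.

\begin{lem}\label{lem:fan}
There is a unimodular refinement $\Sigma$ of $\Sigma_0$, with moderately many cones and
moderate primitive ray generators. Moreover, there is a function $\psi$ on $\Trop(U)$
which is linear on each cone of $\Sigma$, takes moderate integer values on the ray
generators, and is strictly concave, with respect to $\Sigma$, on each maximal cone of
$\Sigma_0$.
\end{lem}

\begin{proof}
\emph{A simplicial refinement.} Let $v_1,\dots,v_n$ be the ray generators of $\Sigma_0$.
Any $N+1$ of them which lie in a maximal cone and span its linear hull satisfy a
relation $\sum c_\rho v_\rho=0$ with moderate integers $c_\rho$. Choose a moderate prime $p$
which exceeds all $|c_\rho|$, and exceeds $n$ times the number of relations. Some
$\xi\in\mathbb F_p$ is not a root of any of the polynomials $\sum c_\rho\xi^\rho$. Let
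$h_\rho\in[0,p)$ represent $\xi^\rho$. Then $\sum c_\rho h_\rho\neq0$ for all relations. On a cone
$\sigma\in\Sigma_0$, set
\[
\psi_1(v)=\max\Big\{\sum\lambda_\rho h_\rho\ \Big|\ v=\sum_{v_\rho\in\sigma}\lambda_\rho v_\rho,\
\lambda_\rho\ge0\Big\}.
\]
These functions are concave and agree on common faces. By the choice of the $h_\rho$,
their domains of linearity are simplicial. They form a fan $\Sigma_1$ with the same
rays as $\Sigma_0$.

\emph{Reducing the multiplicities.} We work with simplicial fans in which an integer
vector, not necessarily primitive, is \emph{marked} on each ray. For a cone $\tau$, let
$G_\tau$ be the quotient of $\Z^M\cap\operatorname{span}\tau$ by the subgroup generated by the
marked vectors of $\tau$. Set $\mu(\tau)=|G_\tau|$. For $\Sigma_1$, these numbers are
moderate. Let $\varepsilon=1/(4N)$.

For each cone $\tau\neq0$, with marked vectors $v_i$, we choose a lattice point
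$v_\tau=\sum\lambda_iv_i$ as follows. If $G_\tau=0$, then all $\lambda_i=1$. Otherwise, we require
that $v_\tau$ is non--zero in $G_\tau$, and that each $\lambda_i$ is $1$ or lies in
$[\varepsilon,1-\varepsilon]$. To find such a point, take an element of $G_\tau$ of prime order $q$.
Represent its $q-1$ non--zero multiples with coefficients in $(0,1]$. Each coefficient is
either always $1$, or runs through $1/q,\dots,(q-1)/q$. So fewer than
$2N\varepsilon q=q/2\le q-1$ of the multiples violate our condition.

A \emph{round} consists of the stellar subdivisions at all the $v_\tau$, which become
marked vectors. It is done in $N$ \emph{steps}, one for each value of $\dim\tau$, in
decreasing order. (The last step only changes the marking.) In a step, each maximal cone
is subdivided at exactly one vector $v=\sum_{i\in I}\lambda_iv_i$, where
$\varepsilon\le\lambda_i\le1$. Its \emph{children} arise by replacing one $v_i$, $i\in I$, by $v$.

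After the round, a maximal cone $\sigma'$ has marked vectors $v_{\tau_1},\dots,v_{\tau_N}$ for a
flag $\tau_1\subset\dots\subset\tau_N=\sigma$. Let $\kappa_i$ be the coefficient in $v_{\tau_i}$ of
the marked vector of $\tau_i$ which is not in $\tau_{i-1}$. Then
$\mu(\sigma')=\mu(\sigma)\prod\kappa_i\le\mu(\sigma)$. Suppose that $\mu(\sigma)>1$, and let $i$ be
minimal with $G_{\tau_i}\neq0$. If $\kappa_i=1$, then $v_{\tau_i}$ would be zero in $G_{\tau_i}$,
because $G_{\tau_{i-1}}=0$. So $\kappa_i\le1-\varepsilon$, and $\mu(\sigma')\le(1-\varepsilon)\mu(\sigma)$.

Hence, the steps give a sequence of fans $\Sigma_1,\Sigma_2,\dots,\Sigma_r=\Sigma$, where $\Sigma$
is unimodular and $r$ is at most $N^{O(1)}$ times the logarithm of a moderate number. In
particular, $(2N)^{O(r)}$ is moderate. A step multiplies the number of maximal cones and the
size of the marked vectors by at most $N$. This proves the first assertion.

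\emph{Concavity.} For $j\ge2$, let $\psi_j$ be linear on the cones of $\Sigma_j$, with value $1$
on the new marked vectors and $0$ on the others. On a maximal cone of $\Sigma_{j-1}$, with
coordinates $t_i$ dual to the marked vectors, we have $\psi_j=\min_{i\in I}t_i/\lambda_i$. For a
linear form $\ell$ on the span of a maximal cone $\sigma$, let $\|\ell\|_\sigma$ be the maximum of
$|\ell|$ on the marked vectors. The norms of a cone and of its children differ by a factor of at
most $C=N/\varepsilon=4N^2$. Set $\theta=1/(8C^2)$ and
\[
\Psi=c_1\psi_1+\sum_{j\ge2}\theta^j\psi_j,
\]
where $c_1$ is a moderate integer to be chosen.

Consider two maximal cones of $\Sigma$ which share a facet and lie in the same cone of
$\Sigma_0$. The \emph{jump} of a continuous piecewise linear function is the difference of
its two linear pieces. It is a multiple of the equation of the facet, and we call it positive if
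the function is strictly concave there. Let $j$ be minimal such that the two cones lie in
different maximal cones of $\Sigma_j$. The jump of $\psi_i$ is zero for $i<j$, and positive for
$i=j$.

Suppose that $j\ge2$, and use the norm of the cone of $\Sigma_{j-1}$ containing both cones. The
jump of $\psi_j$ has the form $t_a/\lambda_a-t_b/\lambda_b$, so its norm is at least $1$. For $i>j$,
the jump of $\psi_i$ has norm at most $2C^{i-j+1}$. Since
$\sum_{i>j}2\theta^iC^{i-j+1}<\theta^j/2$, the jump of $\Psi$ is positive, of norm at least
$\theta^r/2$.

Suppose that $j=1$, and let $\sigma,\sigma'\in\Sigma_1$ contain the two cones. By Cramer's rule, the
norms of $\sigma$ and $\sigma'$ differ by a moderate factor. The jump of $\psi_1$ takes values in
$\mu(\sigma')^{-1}\Z$ on the marked vectors of $\sigma$, so its $\sigma$--norm is at least
$1/\mu(\sigma')$. The jumps of the other $\psi_i$ have moderate norm. So a moderate $c_1$ makes the
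jump of $\Psi$ positive, of norm at least $1$.

Define $\psi$ by rounding the values of $c_2\Psi$ on the marked vectors of $\Sigma$ to integers.
In the norms just used, rounding changes each jump by a moderate amount which does not depend on
$c_2$. Since $\theta^{-r}$ is moderate, all jumps of $\psi$ are positive for a moderate $c_2$. The
cones of $\Sigma_0$ are convex, so $\psi$ is strictly concave on them.
\end{proof}

\begin{prop}\label{prop:weak}
There is a set $W\subseteq\mathbb N^M$ of moderately many moderate vectors with the following
property. Let $Y$ be the blow--up of $\A^N$ along $\langle\F^m\mid m\in W\rangle$. Then $Y$ is an
open subset of the variety $\overline Y$ of Theorem \ref{thm:schoen}. At each point of $Y$, each
monomial in \eqref{eq:ratios} is regular or has a regular inverse. In particular, $\fa\OO_Y$ is
invertible.
\end{prop}

\begin{proof}
Let $\sigma\in\Sigma$ be a maximal cone, with generators $v_1,\dots,v_N$. The maximal minors of
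the matrix $(v_1,\dots,v_N)$ are coprime. So $1$ is an integer combination of them. The coefficients
can be taken moderate, by reducing all but one of them modulo a non--zero minor. The same
combination of adjugate matrices gives moderate integer linear forms $e_1,\dots,e_N$ on $\R^M$ with
$e_i(v_j)=\delta_{ij}$. Let $H_\sigma$ consist of $0$, the $e_i$, and the forms
$\pm(\ell-\sum_i\ell(v_i)e_i)$, where $\ell$ runs through the coordinate forms. Then $H_\sigma$
generates the monoid $\sigma^\vee\cap\Z^M$.

Let $\sigma_0\in\Sigma_0$ be the maximal cone containing $\sigma$. For $\ell\in\mathcal A$, let
$s_\ell\in\{0,\pm1\}$ be the sign of $\ell$ on the relative interior of $\sigma_0$. Set
\[
\gamma=-c_3\sum_{\ell\in\mathcal A}|\ell|+\psi,\qquad
m_\sigma=-c_3\sum_{\ell\in\mathcal A}s_\ell\,\ell+\sum_i\psi(v_i)e_i.
\]
Then $m_\sigma=\gamma$ on $\sigma$. For a suitable moderate integer $c_3$, we have
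$m_\sigma(v)\ge\gamma(v)+1$ for all ray generators $v\notin\sigma$ of $\Sigma$. If $v\in\sigma_0$, this
follows from the strict concavity of $\psi$. If $v\notin\sigma_0$, it follows from
$\sum_\ell(|\ell(v)|-s_\ell\ell(v))\ge1$.

Let $c_4$ be a moderate integer which exceeds $|e(v)|$ for all $e\in\bigcup H_\sigma$ and all ray
generators $v$. Let $W$ be the union of the sets $c_4m_\sigma+H_\sigma$. Then $m(v)\ge c_4\gamma(v)$ for
all $m\in W$ and all $v$. For $m=c_4m_\sigma$, equality holds exactly if $v\in\sigma$. So the
characters in $W$ define a morphism $X_\Sigma\to\PP^{|W|-1}$, and the preimage of the standard chart
of $c_4m_\sigma$ is $X_\sigma$. The coordinates of this chart generate $k[X_\sigma]$. Hence, the morphism
is an immersion, and it embeds the complete variety $\overline Y$ as a closed subvariety. Translating
$W$ does not change the morphism, so we may assume that $W\subseteq\mathbb N^M$.

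The exponent of each monomial in \eqref{eq:ratios} has constant sign on each cone of $\Sigma$. This gives
the assertion on these monomials. It also shows that $(1:x_1:\dots:x_N)$ defines a morphism
$\overline Y\to\PP^N$. The preimage of $\A^N$ is the closure in $\A^N\times\PP^{|W|-1}$ of the graph of
$(\F^m)_{m\in W}$, which is the blow--up $Y$.
\end{proof}

Thus, $Y$ is smooth, and $Y\setminus U=V(\prod_{g\in\F}g)$ is an snc divisor. But $Y\to\A^N$ may be
non--trivial over the zero set of any member, and not just over $V(\fa)$.

\section{Resolution via Translation}\label{sec:transl}

The translations
\[
\varphi_y:\A^N\to\A^N,\quad x\mapsto x+f_1(x)y_1+\dots+f_s(x)y_s,\qquad y=(y_1,\dots,y_s)\in(k^N)^s,
\]
fix $V(\fa)$ pointwise, and move the other points freely. We replace each member by an ideal which
is invariant under them.

\begin{defn}
For $g\in\F$, set $g^\flat=\sum_{\alpha\in\mathbb N^N}\fa^{|\alpha|}\,\partial^\alpha g$. With $W$ as in
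Proposition \ref{prop:weak}, set
\begin{equation}\label{eq:J}
J=\Big(\sum_{m\in W}\ \prod_{g\in\F}(g^\flat)^{m_g}\Big)\cdot\prod_{g\in\F}g^\flat.
\end{equation}
\end{defn}

The shape of $g^\flat$, and its invariance under translations, are those of the homogenized ideals of
\cite{Wl}. The idea of covering a variety by translates of a good open subset is familiar from
Weil's work on birational group actions \cite{We}.

Some derivative of $g$ of order $\deg g$ is a non--zero constant. Hence,
\begin{equation}\label{eq:power}
\fa^{\deg g}\subseteq g^\flat.
\end{equation}
So $V(J)\subseteq V(\fa)$. Clearly, $J$ is generated in moderate degree.

\begin{exmp}
Let $\fa=\langle f\rangle$ with $f=x_2^2-x_1^3$. Up to scalars, the members of $\F$ are $f$, $x_2$, and
some powers of $x_1$. So the boundary of $Y$ contains both coordinate axes. On the other hand,
\[
f^\flat=\langle f\rangle,\qquad x_1^\flat=\langle x_1,x_2^2\rangle,\qquad x_2^\flat=\langle x_2,x_1^3\rangle.
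\]
Each axis has been replaced by a subscheme supported at the cusp.
\end{exmp}

Let $Y^\circ\subseteq Y$ be the open set where all the functions $f_i\,\partial_lg/g$, $g\in\F$, are regular.
We call a derivation \emph{logarithmic} at a point if it preserves the local ring and the ideal of each
boundary component through the point.

\begin{lem}\label{lem:open}
Let $q\in Y^\circ$.
\begin{enumerate}
\item We have $g^\flat\OO_{Y,q}=g\,\OO_{Y,q}$ for all $g\in\F$, and $J\OO_{Y,q}$ is principal.
\item Near $q$, the boundary $Y\setminus U$ is the zero set of $\fa$.
\item The derivations $f_i\partial_l$ are logarithmic at $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Derivatives of members are members or constants. So for $|\beta|=|\alpha|$, a non--zero quotient
$f^\beta\partial^\alpha g/g$ is a product of functions $f_i\,\partial_lh/h$ with $h\in\F$. This gives the first
claim in (1). The second follows, since the ideal generated by the $\F^m$, $m\in W$, is invertible on $Y$.
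By (1) and \eqref{eq:power}, we have $V(g)\subseteq V(\fa)$ near $q$. As $f_1\in\F$, this proves (2).
Finally, $f_i\partial_l$ maps every character to a multiple of itself in $\OO_{Y,q}$. The ring $\OO_{Y,q}$
is a localization of an algebra generated by characters, and the boundary components are defined by
characters. This gives (3).
\end{proof}

\begin{thm}\label{thm:princ}
Let $Z$ be the blow--up of $\A^N$ along $J$. Then $Z$ is smooth, and $\fa\OO_Z$ is the ideal of a divisor
with snc support $E$. The ideals $g^\flat\OO_Z$ are invertible. The derivations $a\,\partial_l$, $a\in\fa$,
are logarithmic along $E$.
\end{thm}

\begin{proof}
Each factor in \eqref{eq:J} is invertible on $Z$, because the product is. Let $P\in Z$ be a closed point,
with image $x\in\A^N$. We will identify $\OO_{Z,P}$ with a local ring of a variety which is \'etale over
$Y^\circ$.

\emph{Choice of a translation.} Regard $g\circ\varphi_y$ as a polynomial in the entries of $y$. By
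Taylor's formula, its coefficients are non--zero scalar multiples of the products
$f^\beta\partial^\alpha g$ with $|\beta|=|\alpha|$, and all these products occur. So they generate $g^\flat$. We
claim that for general $y$, the map $\varphi=\varphi_y$ has the following properties:
\begin{enumerate}
\item[(a)] $\varphi$ is \'etale at $x$.
\item[(b)] $\varphi^*\fa$ and $\fa$ generate the same ideal at $x$.
\item[(c)] $\varphi^*g$ generates $g^\flat\OO_{Z,P}$ for each $g\in\F$.
\end{enumerate}
Condition (a) is open and holds for $y=0$. For (b), note that the vector $(f_i\circ\varphi_y)_i$ is obtained
from $(f_i)_i$ by a polynomial matrix which is the identity for $y=0$. For (c), divide $g\circ\varphi_y$ by
a generator of $g^\flat\OO_{Z,P}$, and evaluate at $P$. The result is a non--zero polynomial in $y$. This
proves the claim. Fix such a $y$, and an open neighborhood $V$ of $x$ on which (a) and (b) hold.

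Now expand $g\circ\varphi_{y+y'}$ in powers of $y'$. The coefficients still generate $g^\flat$, since a
translation of the variables does not change the span of the coefficients of a polynomial. Thus,
$g^\flat$ is generated by the $\fa^{|\alpha|}\varphi^*(\partial^\alpha g)$. By (b), we conclude that
\begin{equation}\label{eq:inv}
\varphi^*(g^\flat)\,\OO_V=g^\flat\OO_V\quad\text{and}\quad\varphi^*J\,\OO_V=J\OO_V.
\end{equation}

\emph{Comparison of the local rings.} Let $Y'$ be the pull--back of $Y$ along $\varphi:V\to\A^N$. It is
\'etale over $Y$, and it is the blow--up of $V$ along $\langle\varphi^*\F^m\mid m\in W\rangle$. By (c), this
ideal generates the first factor of \eqref{eq:J} in $\OO_{Z,P}$, so it is invertible there. Hence,
$\OO_{Z,P}$ dominates a local ring $\OO_{Y',Q}$. Let $q\in Y$ be the image of $Q$.

We show that $q\in Y^\circ$. Let $\chi=f_i\,\partial_lg/g$ be non--zero. We have
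\[
\varphi^*(f_i\,\partial_lg)\in\varphi^*(g^\flat)\,\OO_V=g^\flat\OO_V.
\]
By (c), it follows that $\varphi^*\chi\in\OO_{Z,P}$. If $\chi$ were not regular at $q$, then $\chi^{-1}$ would
lie in the maximal ideal of $\OO_{Y,q}$ by Proposition \ref{prop:weak}. So $\varphi^*\chi^{-1}$ would lie in
the maximal ideal of $\OO_{Z,P}$, a contradiction.

By Lemma \ref{lem:open}(1) and \eqref{eq:inv}, the ideal $J\OO_{Y',Q}$ is invertible. So $\OO_{Y',Q}$ in turn
dominates a local ring $\OO_{Z,P'}$. Since $Z$ is separated, $P'=P$. Therefore,
\[
\OO_{Z,P}=\OO_{Y',Q}.
\]

In particular, $Z$ is smooth at $P$. By (b), the ideal $\fa\OO_{Z,P}$ is the pull--back of $\fa\OO_{Y,q}$ under
an \'etale map. So it is principal with snc support, by Proposition \ref{prop:weak} and Lemma
\ref{lem:open}(2). On $V$, each $\partial_l$ is an $\OO_V$--linear combination of the lifts of the $\partial_j$
along $\varphi$. By (b), each $a\,\partial_l$ is then such a combination of the lifts of the $f_i\partial_j$. These
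are logarithmic by Lemma \ref{lem:open}(3).
\end{proof}

This proves Theorem \ref{thm:main}(1). We summarize the construction in Algorithm \ref{alg:princ}. It allows
for additional members, which we need next.

\begin{algorithm}[H]
\caption{Principalization}\label{alg:princ}
\begin{algorithmic}[1]
\REQUIRE Generators $f_1,\dots,f_s$ of $\fa$, and a finite set $\mathcal H$ of polynomials.
\ENSURE An ideal $J$ as in Theorem \ref{thm:princ}.
\STATE apply Algorithm \ref{alg:proj} to $\{f_1,\dots,f_s\}\cup\mathcal H$ to get $\F$;
\STATE compute $\Trop(U)$ as in Lemma \ref{lem:trop};
\STATE compute $\Sigma$, $\psi$, and $W$ as in Lemma \ref{lem:fan} and Proposition \ref{prop:weak};
\RETURN the ideal \eqref{eq:J};
\end{algorithmic}
\end{algorithm}

Let now $X$, $\fd$, and $S$ be as in Theorem \ref{thm:main}(2). Let $c$ be the codimension of $X$, and let
$F_1,\dots,F_n$ be linearly independent generators of its ideal. Let $\fc$ be generated by the $F_i$ and the
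$c\times c$ minors of their Jacobian matrix. Then $V(\fc)=\Sing(X)$. Set $\fa=\fc\fd$, so that $V(\fa)=S$.

Consider a $c\times c$ submatrix $\Phi=(\partial_lF_i)_{i\in I,\,l\in L}$ of the Jacobian matrix, with
determinant $\Delta$. Define
\[
(h_l)_{l\in L}=\adj(\Phi)\cdot(F_i)_{i\in I}.
\]
The $h_l$ vanish on $X$. By Cramer's rule,
\begin{equation}\label{eq:h}
\partial_mh_l\in\fc\ \text{ for all }m,\qquad
\partial_mh_l\equiv\delta_{lm}\Delta\ \bmod\langle F_1,\dots,F_n\rangle\ \text{ for }m\in L.
\end{equation}
Let $\mathcal H$ be the set of all these $h_l$, for all $\Phi$. The generators of $\fa$ and the elements of
$\mathcal H$ satisfy the assumptions of Lemma \ref{lem:size}.

\begin{thm}\label{thm:emb}
Apply Algorithm \ref{alg:princ} to $\fa=\fc\fd$ and $\mathcal H$. Then the strict transform
$\widetilde X\subseteq Z$ of $X$ is smooth and transversal to all strata of $E$.
\end{thm}

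\begin{proof}
Let $P\in\widetilde X$ be a closed point, and write $\OO=\OO_{Z,P}$. Since $\fa\OO$ is principal, so are
$\fc\OO$ and $\fd\OO$. Let $a\in\fa$ generate $\fa\OO$. The ideal $\fc$ does not vanish identically on
$\widetilde X$, while the $F_i$ do. So $\fc\OO$ is generated by a minor $\Delta$. Consider the corresponding
$h_l$, $l\in L$. They are not constant by \eqref{eq:h}, so they are members.

By \eqref{eq:h} and since $\fa\subseteq\fc$, all the generators $f^\beta\partial^\alpha h_l$ of $h_l^\flat$ with
$\alpha\neq0$ lie in $\fa\fc$. The principal ideal $h_l^\flat\OO$ does not vanish identically on $\widetilde X$,
by \eqref{eq:power}. So it is not generated by $h_l$, but by one of these other generators. It follows that
\[
\eta_l=h_l/(a\Delta)\in\OO.
\]
This function vanishes on $\widetilde X$. For $m\in L$, we compute
\[
a\,\partial_m\eta_l=\frac{\partial_mh_l}{\Delta}-\eta_l\Big(\partial_ma+\frac a\Delta\,\partial_m\Delta\Big).
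\]
Here, $a/\Delta\in\OO$, and the $F_i/\Delta$ are elements of $\OO$ which vanish on $\widetilde X$. By
\eqref{eq:h}, the value of $a\,\partial_m\eta_l$ at $P$ is $\delta_{lm}$.

Let $t_1,\dots,t_e$ be local equations of the components of $E$ through $P$. Since $a\,\partial_m$ is
logarithmic, $a\,\partial_mt_j$ vanishes at $P$. So the $\eta_l$ and the $t_j$ together are part of a regular
system of parameters. In particular, the $\eta_l$ define a smooth germ of codimension $c$. It contains
$\widetilde X$, and hence coincides with it.
\end{proof}

This proves Theorem \ref{thm:main}(2). If the input is homogeneous, then so are all the members and the
generators of $J$. Over $\A^N\setminus\{0\}$, the variety $Z$ is then a $\mathbb G_m$--bundle over the
blow--up of $\PP^{N-1}$ along $J$. This gives the projective statements.

\section{Complexity}\label{sec:compl}

It remains to prove Theorem \ref{thm:main}(3). Over $\Q$, determinants, ranks, and solutions of linear
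systems can be computed in NC, see \cite{Be, Mu}. The same holds for iterated products and determinants of
polynomials in a fixed number of variables, by evaluation and interpolation. Polynomials of moderate degree in
at most $N+1$ variables have moderately many coefficients. Moreover, we may search in parallel through all tuples
of $N^{O(1)}$ moderate integers. We check that the algorithms need only these operations. They will be arranged
in a number of consecutive stages which, for fixed $N$, is polylogarithmic in $d$.

\vspace{0.1cm}\noindent\emph{The projection set.}
For $g,h$ of level $i$, the polynomial $(gh)_{\rm red}$ is the non--zero polynomial $p$ of least degree such
that $gh$ divides $p\,\partial_i(gh)$. So it is found by linear algebra. Its discriminant is computed from a
determinant. Each of the $N$ passes of Algorithm \ref{alg:proj} multiplies the bit lengths by a moderate factor.

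\vspace{0.1cm}\noindent\emph{The tropical variety.}
We use the notation from the proof of Lemma \ref{lem:trop}. The sets $\mathcal B$ are recognized by their Jacobian
determinants. Each chamber contains a moderate integer point $\omega$, and it suffices to compute $E(\omega)$ for
these points. For moderate $a$, the relation $P_a$ is the non--zero solution of least degree of a linear system of
moderate size.

We compute the projections of $E(\omega)$ to blocks of coordinates, doubling the size of the blocks at each stage.
For a single coordinate, we read off the projection from a Newton polygon. For the union of two blocks, the two
known projections give at most $\delta^2$ candidates. Their coordinates have moderate numerators and denominators.
We search for a moderate vector $a$, supported on the two blocks, such that $\langle a,\cdot\rangle$ separates the
candidates. As in the first part of the proof of Lemma \ref{lem:fan}, there is such a vector whose entries are the
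residues of $\xi,\xi^2,\dots$ modulo a moderate prime. The Newton polygon of $P_a$ then shows which candidates
occur. After $O(\log M)$ stages, we know $E(\omega)$, and hence the tuples $(\lambda_g)$.

\vspace{0.1cm}\noindent\emph{The fan.}
Each cell of $\Sigma_0$ has a relative interior point which is a moderate integer combination of one of the bases
from Lemma \ref{lem:trop}. So we can list the cells by their sign vectors. The maximal cones of $\Sigma_1$ are found
by testing all sets of $N$ rays. In each round, every $v_\tau$ is found by searching through the prime $q$ and the
numerators of the $\lambda_i$. For fixed $N$, the number of steps is $O(\log d)$. To write $1$ as a combination of
coprime minors, we adjoin one minor at a time, each time lowering the greatest common divisor. This takes
logarithmically many stages. The function $\psi$ and the set $W$ are then given by the formulas in Section
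\ref{sec:trop}. The constants $c_1,\dots,c_4$ are found by search.

\vspace{0.1cm}\noindent\emph{The ideal $J$.}
We compute the powers and products of ideals in \eqref{eq:J}, and the powers of $\fa$, along balanced binary trees.
After each multiplication, we keep a maximal linearly independent subset of the products of generators. So there are
always moderately many generators. Each of them is a product of moderately many members and constants among their
derivatives, which bounds its bit length.

\vspace{0.1cm}
Altogether, there are moderately many operations, on objects of bit length at most $b^{O(1)}$ times a moderate number.
For fixed $N$, moderate means polynomial in $d$, and $d$ is at most the length of the input if we take it to be the
maximum of $2$ and the input degrees. This completes the proof of Theorem \ref{thm:main}.\hfill$\square$

\vspace{0.2cm}

To conclude, in a fixed number of variables, strong resolution reduces to linear algebra and to combinatorial searches
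of polynomial size, all of which run in parallel. The exponents in our bounds are large. We have not implemented the
algorithm, and make no claim about its practical performance. The double exponential in $N$ comes from Lemma
\ref{lem:size} alone, since all later steps raise $MD$ to a power $N^{O(1)}$. We do not know whether it can be avoided.
Nor do we know whether bounds like ours hold for a functorial resolution, or for a sequence of blow--ups with smooth
centers.

\end{document}
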